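\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{leftmargin=*,label=\textnormal{(\roman*)}}
\numberwithin{equation}{section}

\begin{document}
\title{Loss of the K\"ahler Condition in Ricci Flow Through Singularities}
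\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every complex dimension $n\ge3$, Ricci flow through singularities starting from a smooth K\"ahler metric is not unique and need not remain K\"ahler. Every birational class contains a projective manifold on which the flow can follow the analytic minimal model program through finitely many divisorial contractions, and then continue as a smooth Ricci flow with holonomy $SO(2n)$. The transition takes place at orbifold points created by the flow, and is modeled on gradient expanders. It can change the long-time behavior: a manifold of general type can flow to the K\"ahler--Einstein metric of a variety to which it is not birational, and a threefold of Kodaira dimension zero can flow to positive scalar curvature.
\end{abstract}
\maketitle

\section{Introduction}

In real dimension three, a solution of the Ricci flow
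\begin{equation*}
\partial_t g(t)=-2\Ric(g(t))
\end{equation*}
on a closed manifold has a unique continuation through its singularities \cite{KL,BK}. In higher dimensions, time slices of a flow through singularities are expected to contain orbifold points \cite{Bam}, and a single cone may have many forward evolutions \cite{AK,DOS}. For recent uniqueness results with singular initial data, see \cite{FLS}.

The situation is much better understood for K\"ahler initial data. On a projective manifold with a rational K\"ahler class, Song and Tian \cite{ST} constructed a K\"ahler--Ricci flow which passes through the contractions and flips of the minimal model program. Chen, Hallgren and Lavoyer \cite{CHL1}, building on \cite{GS}, showed that the flow out of a K\"ahler cone singularity with smooth canonical model is modeled on an expander, and proved that it is unique in a natural class of K\"ahler flows. In \cite{CHL2} they described the whole transition through the singular time, for surfaces and under the Calabi ansatz.

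These uniqueness statements come from the complex Monge--Amp\`ere equation, so they assume that the continuation is K\"ahler. A smooth Ricci flow on a closed manifold does preserve the K\"ahler condition. It is therefore natural to ask whether Ricci flow through singularities does so as well, in which case the minimal model program would be dictated by the initial Riemannian metric. The closest result we know of concerns local models: Bamler, Chen and Conlon \cite{BCC} found a non-K\"ahler expander whose asymptotic cone is K\"ahler. In this paper we answer the question in the negative for closed flows with smooth K\"ahler initial data.

We first specify the transitions that we allow. The definition collects the Riemannian properties of the flows in \cite[Theorem A]{CHL1}, and adds continuity of volume and preservation of the lower scalar curvature bound.

\begin{definition}\label{def:resolve}
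Let $(Y,g_0)$ be a closed Riemannian orbifold with isolated singularities, and let $S$ be a set of singular points. A Ricci flow $(g(t))_{t\in(0,t_0]}$ on a closed orbifold $M$ \emph{resolves} $(Y,g_0)$ along $S$ if the following hold.
\begin{enumerate}
\item As $t\to0^+$, $(M,g(t))\to(Y,g_0)$ in the Gromov--Hausdorff topology, and the volumes converge.
\item There is an open embedding $\iota:Y\setminus S\to M$, whose image contains all singular points of $M$, such that $\iota^*g(t)\to g_0$ locally smoothly.
\item $|\Rm(g(t))|\le C/t$ and $R_{g(t)}\ge\min_YR_{g_0}$.
\item For each $y\in S$ there are points $p_\tau\in M$ converging to $y$ such that, as $\tau\to0^+$, the flows $(M,\tau^{-1}g(\tau t),p_\tau)$ converge smoothly to the flow of a gradient expander asymptotic to the tangent cone of $Y$ at $y$.
\end{enumerate}
A \emph{branch} of the Song--Tian flow at time $T$ is obtained by following that flow up to time $T$, and continuing with a Ricci flow which resolves its time-$T$ slice along a nonempty set.
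\end{definition}

Our main result is the following.

\begin{mtheorem}\label{thm:A}
Let $Z$ be a projective manifold of complex dimension $n\ge3$. There are a projective manifold $X$, a birational morphism $X\to Z$, and a nonempty open subset $\mathcal U$ of the ample cone of $X$, such that the following hold for every K\"ahler metric on $X$ whose class is a rational point of $\mathcal U$.
\begin{enumerate}
\item After $2n$ divisorial contractions, the Song--Tian flow exists on a projective orbifold $Y$ with two singular points, for all times in an open interval $I$.
\item At every time $T\in I$, it has a branch which continues on a smooth closed manifold $M$.
\item The metrics of this flow on $M$ have restricted holonomy $SO(2n)$. In particular, they are not K\"ahler for any complex structure.
\item If $n$ is even, then $M$ is not homotopy equivalent to any compact K\"ahler manifold.
\end{enumerate}
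\end{mtheorem}

\begin{remark}
Since $T\in I$ is arbitrary, one smooth K\"ahler metric has uncountably many evolutions. Their time slices are manifolds or orbifolds with isolated singularities. No symmetry is assumed.
\end{remark}

\begin{remark}
The branching occurs at orbifold points produced by earlier singularities, at a time when the Song--Tian flow is smooth in the orbifold sense. We do not claim that there is a non-K\"ahler continuation from the first singular time, nor that the branches are limits of smooth Ricci flows. The construction has no analogue for $n=2$, where the minimal model program creates no singular points.
\end{remark}

One might hope that the ambiguity is confined to small scales, so that all branches have the same outcome. The next two theorems show that this also fails.

\begin{mtheorem}\label{thm:B}
For every $n\ge3$ there is a K\"ahler metric on a projective $n$-fold $X$ of general type with the following properties.
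\begin{enumerate}
\item The Song--Tian flow is immortal, and after rescaling it converges to the K\"ahler--Einstein metric on the canonical model $Y$ of $X$.
\item At every sufficiently large time, it has a branch which continues as a smooth immortal Ricci flow. Up to rescaling and diffeomorphisms, this flow converges smoothly to the K\"ahler--Einstein metric on a canonically polarized manifold $M$ with $K_M^n<K_Y^n$. In particular, $M$ is not birational to $X$.
\end{enumerate}
For $n=3$, one can take $K_Y^3=6144$ and $K_M^3=6016$.
\end{mtheorem}

\begin{mtheorem}\label{thm:C}
There is a K\"ahler metric on a projective threefold of Kodaira dimension zero whose Song--Tian flow is immortal and converges to a flat orbifold, but which at every sufficiently large time has a branch that reaches positive scalar curvature.
\end{mtheorem}

By the maximum principle, the branch in Theorem \ref{thm:C} has no immortal continuation by closed orbifold Ricci flows in which the singular times are discrete and $\min R$ does not drop across them.

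\medskip
\noindent\textbf{Overview.} The proofs rest on a simple observation. Conjugating the last coordinate gives an isometry between the flat cones
\begin{equation}\label{eq:two}
\C^n/\tfrac1k(1,\dots,1,-1)\qquad\text{and}\qquad\C^n/\tfrac1k(1,\dots,1,1).
\end{equation}
For $n\ge3$ the first is terminal, so it can be created by the minimal model program. For $k>n$ the second is not canonical, and it is resolved by an expander of Feldman, Ilmanen and Knopf \cite{FIK}. That a quotient singularity can be stable for one complex structure and unstable for another is known in the physics of closed string tachyons; see \cite{APS}, and \cite{MNP} for terminal threefold singularities.

In Section \ref{sec:prelim} we recall the expanders, and construct Song--Tian flows which create the first singularity in \eqref{eq:two}. In Section \ref{sec:glue} we resolve an arbitrary Riemannian orbifold metric at such points. The results of \cite{GS,CHL1} do not apply, since the expander has curvature of mixed sign and the metric is not K\"ahler for the complex structure of the expander. We instead solve the equation to high order in $\sqrt t$, and remove the error by the maximum principle. This also gives continuous dependence on the initial metric. Theorem \ref{thm:A} is proved in Section \ref{sec:A}. In Section \ref{sec:long} we prove Theorems \ref{thm:B} and \ref{thm:C}, using quotients of products of curves, on which both complex structures in \eqref{eq:two} exist globally.

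\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions and notation}
Throughout, $n\ge3$ is the complex dimension. We use the Riemannian normalizations of $\Delta$ and of the scalar curvature $R$. A divisor $H$ is identified with the class $4\pi c_1(H)$, so that K\"ahler classes evolve by $[\omega(t)]=[\omega(0)]+tK$. On $\C^n$ we write $r=|z|$, and we let $\delta$ and $\omega_\delta$ denote the Euclidean metric and its K\"ahler form. The curvature action $\mathring R$ on symmetric $2$-tensors has the sign for which $\mathring Rg=\Ric$. The Lichnerowicz Laplacian is
\begin{equation*}
\Delta_Lh=\Delta h+2\mathring Rh-\Ric\circ h-h\circ\Ric.
\end{equation*}

\subsection{The Feldman--Ilmanen--Knopf expanders}
Fix $k>n$. Let $E$ be the total space of $\mathcal O(-k)\to\PP^{n-1}$, with zero section $D$. Thus $E\setminus D=(\C^n\setminus\{0\})/\Z_k$, where $\Z_k$ acts by scalars. By \cite{FIK}, $E$ carries a complete gradient K\"ahler--Ricci expander $g_E$ asymptotic to the flat cone. Explicitly, $\omega_E=2\ddb P(\log r^2)$, where the function $f=P'\ge k-n$ satisfies
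\begin{equation*}
P''=f-(k-n)^nf^{1-n}e^{k-n-f},\qquad f\sim r^2/4\quad\text{as }r\to\infty.
\end{equation*}
From this one reads off
\begin{equation}\label{eq:soliton}
\nabla^2f=\Ric+\tfrac12g_E,\qquad\nabla f=\tfrac12r\partial_r,\qquad R=f-|\nabla f|^2=(k-n)^nf^{1-n}e^{k-n-f}>0.
\end{equation}
Moreover $\omega_E=\omega_\delta+\ddb u_E$ on $E\setminus D$, where
\begin{equation}\label{eq:gauss}
|\partial^\alpha u_E|\le C_\alpha e^{-r^2/5}\qquad\text{on }\{r\ge1\}.
\end{equation}
The dilations $z\mapsto\epsilon z$ extend to automorphisms $\Theta_\epsilon$ of $E$. The associated Ricci flow $g_E(t)$ is given by $\Theta_{\sqrt t}^*g_E(t)=tg_E$.

\begin{lemma}\label{lem:holE}
The holonomy group of $g_E$ is $U(n)$.
\end{lemma}
\begin{proof}
The manifold $E$ is simply connected. Suppose it is a nontrivial Riemannian product. One factor is noncompact, and the curvature tends to zero at infinity, so the other factor is flat, hence Euclidean. The same argument then shows that the first factor is flat, contradicting $R>0$. Thus $g_E$ is irreducible, K\"ahler and not Einstein, and Berger's classification applies.
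\end{proof}

Set $\Delta_f=\Delta+\nabla_{\nabla f}$ and $L=\Delta_f+2\mathring R$. By \eqref{eq:soliton},
\begin{equation}\label{eq:L}
L=\Delta_L+\mathcal L_{\nabla f}-1.
\end{equation}
Let $\cS$ be the Fr\'echet space of smooth tensors $h$ on $E$, of a given type, such that $f^le^{f/2}|\nabla^jh|$ is bounded for all $j,l\ge0$.

The next lemma uses the linear stability of K\"ahler expanders. This is due to Naff and Ozuch \cite{NO} in real dimension four, and to Lavoyer and Thompson in general (see \cite[Section 1]{DOS}). We include a proof of what we need.

\begin{lemma}\label{lem:linear}
For every $\mu>0$, the operator $\mu-L$ on symmetric $2$-tensors and the operator $\mu-\Delta_f$ on functions are isomorphisms $\cS\to\cS$.
\end{lemma}
\begin{proof}
We first show that $\int\langle Lh,h\rangle e^f\le0$ for compactly supported $h$. Since $L$ preserves the orthogonal splitting into $J$-invariant and $J$-anti-invariant tensors, we treat these separately.

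If $h$ is $J$-invariant, then $-\Delta_L$ acts on the form $h(J\cdot,\cdot)$ as the Hodge Laplacian. Hence $-\Delta_L-\mathcal L_{\nabla f}$ acts as the Hodge Laplacian of the weight $e^f$. This is nonnegative, and the claim follows from \eqref{eq:L}.

An anti-invariant tensor is the real part of a symmetric tensor $v_{\bar a\bar b}$. In a unitary frame, put
\begin{equation*}
A=\int R_{d\bar c}\,v_{\bar d\bar b}\overline{v_{\bar c\bar b}},\qquad B=\int R_{a\bar cd\bar b}\,v_{\bar a\bar d}\overline{v_{\bar c\bar b}}=-\int\langle\mathring Rv,v\rangle.
\end{equation*}
Integrating by parts and commuting derivatives gives
\begin{align*}
\int|\nabla^{0,1}v|^2+A+B&=\frac12\int|\nabla_{\bar c}v_{\bar a\bar b}-\nabla_{\bar a}v_{\bar c\bar b}|^2+\int|\nabla_av_{\bar a\bar b}|^2\ge0,\\
\int|\nabla^{1,0}v|^2&=\int|\nabla^{0,1}v|^2+2A.
\end{align*}
Therefore $\int(|\nabla v|^2-2\langle\mathring Rv,v\rangle)\ge0$. The claim now follows from $\Delta f>0$ and
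\begin{equation}\label{eq:conj}
-e^{f/2}Le^{-f/2}=-\Delta-2\mathring R+\tfrac14|\nabla f|^2+\tfrac12\Delta f.
\end{equation}

By \eqref{eq:soliton}, the operator \eqref{eq:conj} equals $-\Delta+\frac14f+V$, where $V$ is bounded with all derivatives. Since it is nonnegative, the equation $(-\Delta+\frac14f+V+\mu)v=w$ has a unique $L^2$ solution for each $w\in L^2$. Testing with truncations of $f^lv$, and using $|\nabla f|^2\le f$, we find
\begin{equation*}
\int f^{l+1}|v|^2\le C_l\int f^l(|v|^2+|w|^2).
\end{equation*}
By induction on $l$ and local elliptic estimates, $v$ and its derivatives decay faster than any power of $f$ if those of $w$ do, with continuous dependence. The proof for functions is the same, without the curvature term.
\end{proof}

\subsection{Song--Tian flows which create orbifold points}
We use the following special case of the results of \cite{ST}. For orbifold regularity, see also \cite{SW}.

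\begin{theorem}[Song--Tian]\label{thm:ST}
Let $X_0$ be a projective manifold with a K\"ahler metric in an ample rational class $H_0$. Let $X_0\to X_1\to\dots\to X_m$ be extremal divisorial contractions, and let $H_i$ be the pushforward of $H_0$ to $X_i$. Suppose that there are times $0=T_0<T_1<\dots<T_{m+1}\le\infty$ such that $H_i+tK_{X_i}$ is ample for $t\in[T_i,T_{i+1})$, and is pulled back from $X_{i+1}$ at $t=T_{i+1}$ when $i<m$.

Then the K\"ahler--Ricci flow has a unique continuation through $T_1,\dots,T_m$ with locally bounded potentials. On $(T_i,T_{i+1})$ it is a flow on $X_i$ in the class $H_i+tK_{X_i}$. If $X_i$ is an orbifold, it is a smooth orbifold K\"ahler--Ricci flow on this interval.
\end{theorem}

\begin{prop}\label{prop:reach}
Let $Y$ be a projective variety whose singularities are finitely many points of types $\frac1{k_i}(1,\dots,1,-1)$. Then $Y$ is terminal. There are a resolution $\sigma:X\to Y$ and a nonempty open subset $\mathcal U$ of the ample cone of $X$ with the following property. For every rational class in $\mathcal U$, the Song--Tian flow reaches $Y$ after $\sum_i(k_i-1)$ contractions of a divisor to a point, and all intermediate varieties are orbifolds with isolated singularities.
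\end{prop}
\begin{proof}
Consider one singular point, of order $k$. It is the toric singularity of the cone $\langle e_1,\dots,e_n\rangle$ in the lattice $\Z^n+\Z w$, where $w=\frac1k(-1,\dots,-1,1)$. This lattice has the basis $e_1,\dots,e_{n-1},w$. Put
\begin{equation*}
v_j=e_1+\dots+e_{n-1}+jw,\qquad0\le j\le k,
\end{equation*}
so that $v_k=e_n$. For $1\le l\le k$, let $\Sigma_l$ be the fan with maximal cones
\begin{equation*}
\langle e_1,\dots,e_{n-1},v_l\rangle,\qquad\langle e_1,\dots,\widehat{e_i},\dots,e_{n-1},v_j,v_{j+1}\rangle\quad(1\le i<n,\ l\le j<k).
\end{equation*}
The first cone is of type $\frac1l(1,\dots,1,-1)$ and the others are smooth. Thus $\Sigma_k$ is the original cone and $\Sigma_1$ is a resolution. The passage from $\Sigma_l$ to $\Sigma_{l+1}$ contracts the divisor $F_l$ of the ray $v_l$ to a point. The discrepancy of $F_j$ over $Y$ is
\begin{equation*}
a_j=(n-2)(k-j)/k>0.
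\end{equation*}

Consider a divisor $-\sum_{j=l}^{k-1}\beta_jF_j$ on the variety of $\Sigma_l$. Put $\beta_k=0$ and $b_j=(j+1)\beta_j-j\beta_{j+1}$. The interior walls of $\Sigma_l$ give the relations
\begin{equation*}
e_1+\dots+e_{n-1}+jv_{j+1}=(j+1)v_j\quad(l\le j<k),\qquad v_{j-1}+v_{j+1}=2v_j\quad(l<j<k).
\end{equation*}
The degrees of the divisor on the corresponding curves are positive multiples of $b_j$ and of $b_j-b_{j-1}$. So it is ample over $Y$ exactly when $0<b_l<\dots<b_{k-1}$.

Choose $0<T_1<\dots<T_{k-1}$, and define $c_j$ by $c_k=0$ and $(j+1)c_j-jc_{j+1}=(n-2)T_j$. For $\beta_j=c_j-ta_j$ we obtain
\begin{equation}\label{eq:bj}
b_j=(n-2)(T_j-t).
\end{equation}

Let $X$ be obtained by using $\Sigma_1$ at every singular point, and choose the times belonging to different points to be distinct. For $H$ ample on $Y$, put $H_0=\sigma^*H-\sum c_jF_j$, where the sum runs over all the points. Then
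\begin{equation*}
H_0+tK_X=\sigma^*(H+tK_Y)-\sum(c_j-ta_j)F_j.
\end{equation*}
Let $t$ be zero or one of the chosen times, and consider the model on which all $F_j$ with $T_j\le t$ have been contracted. By \eqref{eq:bj}, the pushforward of $H_0+tK_X$ to this model is ample over $Y$. If $t>0$, it pulls back to the corresponding class on the preceding model. After multiplying all the times by a small constant, these finitely many classes are ample. By convexity, the hypotheses of Theorem \ref{thm:ST} hold. These conditions are open in $(H,T_j)$, and $(H,T_j)$ are linear coordinates on $N^1(X)_\R$.
\end{proof}

\section{Flowing out of orbifold points}\label{sec:glue}

In this section, $Y$ is a closed orbifold of real dimension $2n$ with isolated singularities. We fix $k>n$ and a set $S$ of singular points, each having a chart in $\C^n/\Z_k$ with $\Z_k$ acting by scalars. Let $\pi:M\to Y$ be obtained by replacing these charts with the corresponding neighborhoods of $D$ in $E$.

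\begin{theorem}\label{thm:glue}
Let $g_0$ be a smooth orbifold metric on $Y$. There is a Ricci flow $(g(t))_{t\in(0,t_0]}$ on $M$ with the following properties.
\begin{enumerate}
\item It resolves $(Y,g_0)$ along $S$, and the expander at each point of $S$ is $(E,g_E)$.
\item If $g_{0,i}\to g_0$ smoothly, then for large $i$ there are such flows $(g_i(t))_{t\in(0,t_0]}$ resolving $g_{0,i}$, with $g_i(t_0)\to g(t_0)$ smoothly.
\item If $g_0$ is K\"ahler for a complex structure in which the above charts are holomorphic, then $g(t)$ is K\"ahler for the induced complex structure on $M$.
\end{enumerate}
\end{theorem}

We write the proof for a single point in $S$; in general one makes the same local construction at every point. After a complex linear change of coordinates, $g_0=\delta$ at the origin. In (ii), we arrange the same for $g_{0,i}$ by pulling back with diffeomorphisms which converge to the identity.

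\subsection{Construction of the approximating solutions}
Let $g_Y(t)$ be the orbifold Ricci flow starting from $g_0$. It is smooth up to $t=0$, and depends continuously on $g_0$. Since $k\ge4$, there are no nonzero $\Z_k$-invariant $3$-tensors at the origin. Hence in the chart
\begin{equation}\label{eq:quad}
g_Y(t)-\delta=O(r^2+t).
\end{equation}

Fix a small $r_0>0$, and a smooth function $\chi_0:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\chi=\chi_0(r/\sqrt t)$ and $\zeta=1-\chi_0(r/r_0)$. We only consider $t\ll r_0^2$. For a time-dependent function or $2$-tensor $h(t)$ on $\{r<3r_0\}$, define
\begin{equation*}
h^\sharp(\epsilon)=\epsilon^{-2}\Theta_\epsilon^*h(\epsilon^2).
\end{equation*}
We call $h$ \emph{rapid} if it is supported in $\{r\le2r_0\}$ and $h^\sharp$ extends to a smooth map $[0,\epsilon_0]\to\cS$. It is rapid \emph{of order $j$} if in addition $h^\sharp=O(\epsilon^j)$ in $\cS$. In that case, for a $2$-tensor,
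\begin{equation}\label{eq:order}
|(\nabla^{g_E(t)})^lh|_{g_E(t)}\le C_lt^{(j-l)/2}.
\end{equation}

Our reference metric on $M$ is $\tilde g(t)=g_Y(t)$ outside $\{r\le2r_0\}$, and
\begin{equation}\label{eq:ref}
\tilde g(t)=g_E(t)+\chi\,(g_Y(t)-\delta)-(1-\zeta)(g_E(t)-\delta)+\eta(t)
\end{equation}
in the chart. Here $\eta$ is a fixed rapid tensor of order $2$. It can be taken to be zero, except in the K\"ahler case, where it is chosen in Subsection \ref{sec:kahler}. In (ii) we use the same $\eta$ for all $i$.

Norms and derivatives below are taken with respect to $\tilde g(t)$. By \eqref{eq:gauss} and \eqref{eq:quad},
\begin{equation}\label{eq:refbounds}
|\tilde\nabla^l\Rm(\tilde g)|+|\tilde\nabla^l\partial_t\tilde g|\le C_lt^{-1-l/2}.
\end{equation}
We will solve the Ricci--DeTurck equation $\cP(g)=0$, where
\begin{equation*}
\cP(g)=\partial_tg+2\Ric(g)-\mathcal L_Wg,\qquad W^c=W(g,\tilde g)^c=g^{ab}(\Gamma^c_{ab}-\tilde\Gamma^c_{ab}).
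\end{equation*}

\begin{prop}\label{prop:formal}
For each $N\ge2$ there is a rapid tensor $h$ of order $2$ such that $t\cP(\tilde g+h)$ is rapid of order $N+1$. The Taylor polynomial of $h^\sharp$ of degree $N$ is uniquely determined by this property, and $h$ can be chosen to depend continuously on $g_0$.
\end{prop}
\begin{proof}
Let $h$ be rapid of order $2$, and put $g=\tilde g+h$. Since $\nabla f=\frac12r\partial_r$,
\begin{equation}\label{eq:sharp}
(t\cP(g))^\sharp=\big(\tfrac12\epsilon\partial_\epsilon+1-\mathcal L_{\nabla f}\big)g^\sharp+2\Ric(g^\sharp)-\mathcal L_{W(g^\sharp,\tilde g^\sharp)}g^\sharp.
\end{equation}
The components of $g_Y^\sharp$ are those of $g_Y$ evaluated at $(\epsilon z,\epsilon^2)$. They are smooth up to $\epsilon=0$, and each of their derivatives in $(z,\epsilon)$ grows at most polynomially in $r$. In particular \eqref{eq:sharp} is smooth up to $\epsilon=0$.

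On $\{r\ge2\}\subset E$, the right side of \eqref{eq:sharp} vanishes if $(g^\sharp,\tilde g^\sharp)$ is replaced by $(g_Y^\sharp,g_Y^\sharp)$. By \eqref{eq:gauss}, the difference between these two pairs, and each of its $\epsilon$-derivatives, has the decay of an element of $\cS$. Hence $t\cP(g)$ is rapid. It has order $2$, because $g^\sharp$ and $\tilde g^\sharp$ equal $g_E+O(\epsilon^2)$ at each point, and $g_E$ is a stationary solution.

For $j\ge2$ and $h_j\in\cS$, add $\epsilon^j(\Theta_\epsilon^*\zeta)h_j$ to $h^\sharp$. This leaves the Taylor coefficients of \eqref{eq:sharp} of degree less than $j$ unchanged. The linearization of $2\Ric(g)-\mathcal L_Wg$ at $g=\tilde g=g_E$ is $-\Delta_L$. So, by \eqref{eq:L}, the coefficient of $\epsilon^j$ changes by
\begin{equation*}
(\tfrac j2-L)h_j.
\end{equation*}
By Lemma \ref{lem:linear}, exactly one choice of $h_j\in\cS$ makes this coefficient vanish, and it depends continuously on the data. We apply this for $j=2,\dots,N$.
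\end{proof}

\subsection{Taking the limit}\label{sec:limit}
The operator $\cP$ has the form
\begin{equation*}
\cP(g)=\partial_tg-g^{ab}\tilde\nabla_a\tilde\nabla_bg+g^{-1}*g*\Rm(\tilde g)+g^{-1}*g^{-1}*\tilde\nabla g*\tilde\nabla g.
\end{equation*}
Suppose that $g_1,g_2$ are within a small dimensional constant $c_n$ of $\tilde g$, and that $t^{l/2}|\tilde\nabla^lg_2|\le1$ for $l=1,2$. By \eqref{eq:refbounds}, the difference $v=g_1-g_2$ satisfies
\begin{equation*}
|\partial_tv-g_1^{ab}\tilde\nabla_a\tilde\nabla_bv|\le C\big(t^{-1}|v|+t^{-1/2}|\tilde\nabla v|+|\tilde\nabla v|^2\big)+|\cP(g_1)-\cP(g_2)|.
\end{equation*}
The gradient terms can be absorbed in the evolution of $|v|^2$, which gives
\begin{equation}\label{eq:compare}
(\partial_t-g_1^{ab}\tilde\nabla_a\tilde\nabla_b)|v|^2\le\frac{C_0}t|v|^2+t|\cP(g_1)-\cP(g_2)|^2.
\end{equation}
The constant $C_0$ depends only on $n$ and on the bound \eqref{eq:refbounds} for $l=0$.

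Fix $N\ge\max\{C_0,2\}$, and let $\hat g=\tilde g+h$ be given by Proposition \ref{prop:formal}. By \eqref{eq:order}, $\hat g$ satisfies the assumptions on $g_2$ for small $t$, and $t|\cP(\hat g)|^2\le Ct^N$.

For $s>0$, let $g^s$ solve $\cP(g^s)=0$ with $g^s(s)=\hat g(s)$. As long as $|g^s-\tilde g|\le c_n$, the maximum principle applied to \eqref{eq:compare} gives
\begin{equation*}
|g^s-\hat g|^2\le Ct^{N+1},
\end{equation*}
with $C$ independent of $s$. A Ricci--DeTurck flow which is this close to its reference metric satisfies derivative estimates of all orders \cite{Shi,Sim}; see \cite[Appendix A]{BK} for time-dependent reference metrics. These estimates are local, so they also hold in orbifold charts. Hence $g^s$ exists on $[s,t_0]$ for some $t_0>0$ independent of $s$.

Now apply interior Schauder estimates at scale $\sqrt t$ to the equation for $g^s-\hat g$, and let $s\to0$ along a subsequence. We obtain a solution $g$ of $\cP(g)=0$ on $M\times(0,t_0]$ with
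\begin{equation}\label{eq:close}
t^{l/2}|\tilde\nabla^l(g-\hat g)|\le C_lt^{(N+1)/2},\qquad t^{l/2}|\tilde\nabla^l(g-\tilde g)|\le C_lt.
\end{equation}
On compact subsets of $Y\setminus S$, the reference metrics and the initial data $\hat g(s)$ are bounded in every $C^l$ norm, uniformly in $s$. The local estimates then hold up to the initial time. Therefore $g$ extends smoothly to $(Y\setminus S)\times[0,t_0]$, with $g(0)=g_0$.

After shrinking $t_0$, the solution satisfying \eqref{eq:close} is unique. Indeed, for the difference $v$ of two such solutions, \eqref{eq:compare} gives
\begin{equation*}
\sup|v(t)|^2\le(t/s)^{C_0}\sup|v(s)|^2\le Ct^{C_0}s^{N+1-C_0}\longrightarrow0\qquad\text{as }s\to0.
\end{equation*}
If $g_{0,i}\to g_0$ smoothly, then $N$, $t_0$ and all the constants above can be taken independent of large $i$. Every subsequential limit of the solutions $g_i$ satisfies \eqref{eq:close}, and so equals $g$. Thus $g_i(t_0)\to g(t_0)$ smoothly.

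\subsection{Convergence to the initial data}
Let $\Phi_t$ solve $\partial_t\Phi_t=-W\circ\Phi_t$ with $\Phi_{t_0}=\operatorname{id}$. Then $\Phi_t^*g(t)$ is a Ricci flow, and we have just proved Theorem \ref{thm:glue}(ii) for it. We now check Definition \ref{def:resolve}.

The vector field $W$ is smooth on $(Y\setminus S)\times[0,t_0]$. For $x\in Y\setminus S$, let $\iota(x)$ be the position at time $t_0$ of the integral curve of $-W$ which starts from $x$ at time $0$. Then $\iota$ is an open embedding, and $\Phi_t\circ\iota\to\operatorname{id}$ locally smoothly. This proves (ii) of the definition.

Outside $\{r\le t^{1/4}\}$, the metric $g(t)$ is $(1+o(1))$-bi-Lipschitz to $g_0$. The diameter and volume of $\{r\le t^{1/4}\}$ tend to zero, which proves (i). By \eqref{eq:ref} and \eqref{eq:close}, we have $|\Rm|\le C/t$, and $g^\sharp(\epsilon)\to g_E$ and $W(g^\sharp,\tilde g^\sharp)\to0$ locally smoothly. This proves (iv) and the first half of (iii).

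It remains to bound the scalar curvature. In the chart we have
\begin{equation*}
|(\nabla^{g_E(t)})^l(g(t)-g_E(t))|\le C(r^2+t)^{1-l/2}\quad(l\le2),\qquad|\Rm(g_E(t))|\le C(r^2+t)^{-1}.
\end{equation*}
Since $R_{g_E}>0$, it follows that $R\ge-C$ on $M\times(0,t_0]$. Along the Ricci flow, $w=(\min R_{g_0}-R)_+$ is thus a bounded subsolution of the heat equation, and
\begin{equation*}
\frac d{dt}\int_Mw\le-\int_MRw\le C\int_Mw.
\end{equation*}
By (i) and (ii), $\int_Mw\to0$ as $t\to0$. Hence $w=0$, and Theorem \ref{thm:glue}(i) is proved.

\subsection{The K\"ahler case}\label{sec:kahler}
Suppose that $g_0$ is K\"ahler and the chart is holomorphic. Write $\omega_0=\omega_\delta+\ddb u_0$, with $u_0$ invariant and $u_0(0)=0$. The only invariant monomials of degree $1$, $2$ or $3$ are the $z_a\bar z_b$. Since $g_0=\delta$ at the origin, it follows that $u_0=O(r^4)$. Put
\begin{equation*}
u(t)=u_0+2\int_0^t\log\frac{\omega_Y(t')^n}{\omega_\delta^n}\,dt',\qquad u_E(t)=tu_E(z/\sqrt t).
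\end{equation*}
Then $\omega_Y(t)=\omega_\delta+\ddb u(t)$ and $u=O((r^2+t)^2)$. Also $\partial_tu_E(t)=2\log(\omega_E(t)^n/\omega_\delta^n)$, since the difference of the two sides is pluriharmonic and decays at infinity.

We choose the reference metric with K\"ahler form
\begin{equation*}
\tilde\omega=\omega_\delta+\ddb\big(\zeta u_E(t)+\chi u(t)\big).
\end{equation*}
It has the form \eqref{eq:ref}, where $\eta$ consists of the terms containing derivatives of $\zeta$ or $\chi$. These are rapid of order $2$. The function
\begin{equation*}
e=2\log\frac{\tilde\omega^n}{\omega_\delta^n}-\partial_t\big(\zeta u_E(t)+\chi u(t)\big)
\end{equation*}
vanishes for $r\le\sqrt t$ and for $r\ge2r_0$, and $te$ is rapid of order $2$. Moreover, $\tilde\omega+\ddb\varphi$ solves the K\"ahler--Ricci flow if
\begin{equation}\label{eq:MA}
\partial_t\varphi-2\log\frac{(\tilde\omega+\ddb\varphi)^n}{\tilde\omega^n}-e=0.
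\end{equation}

The proof of Proposition \ref{prop:formal} applies to \eqref{eq:MA}, with $\frac j2+1-\Delta_f$ in place of $\frac j2-L$. It gives a rapid $\varphi$ of order $2$ for which $t$ times the left side of \eqref{eq:MA} is rapid of order $N+1$. Let $\hat g'$ be the metric of $\tilde\omega+\ddb\varphi$.

The vector field $W$ vanishes for two metrics which are K\"ahler for the same complex structure. Hence $t\cP(\hat g')$ is rapid of order $N+1$. By the uniqueness in Proposition \ref{prop:formal}, so is $\hat g'-\hat g$. We may therefore use $\hat g'$ instead of $\hat g$ in Subsection \ref{sec:limit} without changing the limit $g$. With this choice the solutions $g^s$ are K\"ahler--Ricci flows. So $g$ is K\"ahler and $W=0$, which completes the proof of Theorem \ref{thm:glue}. \qed

\section{Non-K\"ahler branches: Proof of Theorem \ref{thm:A}}\label{sec:A}

\subsection{Construction of the branches}
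Put $k=n+1$, and let $Y\to Z$ be the weighted blow-up of two points, with weights $(1,\dots,1,k)$ in local coordinates. The exceptional divisors $F_1,F_2$ are isomorphic to $\PP(1,\dots,1,k)$, and $-F_i|_{F_i}$ is ample. The singular set $S$ of $Y$ consists of one point on each $F_i$, of type $\frac1k(1,\dots,1,-1)$. Proposition \ref{prop:reach} provides $X$ and $\mathcal U$, and proves (i).

Fix $T\in I$. Let $g_0$ be the Song--Tian metric on $Y$ at time $T$, and let $J$ be the complex structure of $Y$. At a point of $S$, choose holomorphic orbifold coordinates $w$ which diagonalize the action and are unitary at the origin. In the coordinates
\begin{equation}\label{eq:z}
z=(w_1,\dots,w_{n-1},\bar w_n)
\end{equation}
the group acts by scalars. Theorem \ref{thm:glue} gives a Ricci flow on a smooth closed manifold $M$ which resolves $(Y,g_0)$ along $S$. This proves (ii).

\subsection{Holonomy}
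We measure time from $T$. Since holonomy is invariant under diffeomorphisms, we may work with the Ricci--DeTurck solution $g(t)$ of Section \ref{sec:glue}.

The restricted holonomy group $G$ of a Ricci flow on a closed manifold is independent of time, up to conjugacy \cite{Ham,Kot}. Suppose that $G\ne SO(2n)$. The rescaled metrics converge to $g_E$, and $E$ is simply connected. So by Lemma \ref{lem:holE}, the compact group $G$ contains a conjugate of $U(n)$. As $U(n)$ is a maximal connected subgroup of $SO(2n)$, the two groups are equal. Hence each $g(t)$ has a parallel complex structure $J_t$, which is globally defined up to sign.

Along a sequence $t\to0$, the structures $\pm J_t$ converge on $Y\setminus S$ to a $g_0$-parallel structure $\pm J'$. After rescaling at a point of $S$, they converge to the complex structure $\pm J_E$ of $E$, again by Lemma \ref{lem:holE}.

To compare these two limits, fix $A\ge2$. In the coordinates $z$, the estimates \eqref{eq:gauss}, \eqref{eq:quad} and \eqref{eq:close} give
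\begin{equation*}
|\partial g(t)|\le C\big(r+t^{-1/2}e^{-r^2/5t}\big)\qquad\text{on }\{A\sqrt t\le r\le r_0\}.
\end{equation*}
Along a radial segment from radius $A\sqrt t$ to radius $r$, the components of $J_t$ therefore change by at most $C(r^2+e^{-A^2/5})$. Letting $t\to0$ and then $A\to\infty$, we find
\begin{equation*}
\pm J'=J_E+O(r^2).
\end{equation*}

By \eqref{eq:z}, the parallel endomorphism $\pm JJ'$ tends at the origin to a symmetric involution which commutes with $J$, and whose eigenspaces have real dimensions $2$ and $2n-2$. Being parallel, it has these properties everywhere. Since $n\ge3$, its eigenbundle $\mathcal V$ of rank two is well defined, parallel and $J$-invariant. It extends over the orbifold points by radial parallel transport. Let $\omega_{\mathcal V}$ be the component of the K\"ahler form $\omega_0$ along $\mathcal V$. This is a closed semipositive $(1,1)$-form on $Y$ with $\omega_{\mathcal V}^2=0$.

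The divisor $F_1$ has the real cohomology ring of $\PP^{n-1}$, and $n-1\ge2$. Thus $[\omega_{\mathcal V}]|_{F_1}=0$, and so
\begin{equation*}
\int_{F_1}\omega_{\mathcal V}\wedge\omega_0^{n-2}=0.
\end{equation*}
By semipositivity $\omega_{\mathcal V}|_{F_1}=0$, which means that $TF_1=\mathcal V^\perp$. By the local de Rham splitting, the normal bundle $\mathcal V|_{F_1}$ is then flat. Hence $F_1\cdot\Gamma=0$ for any curve $\Gamma\subset F_1$ avoiding the singular point. This contradicts the ampleness of $-F_1|_{F_1}$, and proves (iii).

\subsection{Topology}
Let $n$ be even, and orient $M$ compatibly with $(Y,J)$. Let $D_1,D_2\subset M$ be the two copies of $D$. The links of the singular points are rational homology spheres, so
\begin{equation*}
H^2(M;\R)=\pi^*H^2(Y;\R)\oplus\R[D_1]\oplus\R[D_2].
\end{equation*}
The four classes $[D_1],[D_2],\pi^*[F_1],\pi^*[F_2]$ have vanishing pairwise products. Since $b_2(D_i)=b_2(F_i)=1$, each of them, say $c$, satisfies
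\begin{equation}\label{eq:rankone}
c\cdot H^2(M;\R)=\R c^2.
\end{equation}
As $n$ is even, $F_i^n<0$. As \eqref{eq:z} reverses orientation, $D_i^n=-(-k)^{n-1}>0$.

Suppose that a compact K\"ahler manifold is homotopy equivalent to $M$, and let $\kappa$ be its K\"ahler class. Whichever orientation it induces, two of the four classes, $c_1$ and $c_2$, satisfy $c_i^n>0$.

Let $\alpha\in H^{2,0}$, and write $c_i\alpha=\lambda c_i^2$ using \eqref{eq:rankone}. Since $2(n-1)>n$, we have $0=c_i\alpha^{n-1}=\lambda^{n-1}c_i^n$. Hence $c_i\alpha=0$. By the Hodge--Riemann relations, the real class $c_i$ is of type $(1,1)$.

Writing $c_i\kappa=\lambda_ic_i^2$, we obtain
\begin{equation*}
c_i^2\kappa^{n-2}=\lambda_i^{n-2}c_i^n\ge0,\qquad c_1c_2\kappa^{n-2}=0.
\end{equation*}
So the form $(a,b)\mapsto ab\kappa^{n-2}$ is positive semidefinite on a two-dimensional subspace of $H^{1,1}_\R$. This contradicts the Hodge index theorem, and completes the proof of Theorem \ref{thm:A}. \qed

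\section{Long-time behavior: Proofs of Theorems \ref{thm:B} and \ref{thm:C}}\label{sec:long}

We use the following known results on smooth flows.

\begin{theorem}\label{thm:known}
Let $N$ be a compact K\"ahler manifold.
\begin{enumerate}
\item If $K_N$ is ample, then every K\"ahler--Ricci flow on $N$ is immortal, and $g(t)/2t$ converges smoothly to the K\"ahler--Einstein metric $g_{KE}$ \cite{Cao,Tsu,TZ}.
\item If $c_1(N)=0$, then every K\"ahler--Ricci flow on $N$ is immortal, and converges smoothly to a Ricci-flat metric \cite{Cao}.
\item Suppose that $K_N$ is ample and that all infinitesimal deformations of $N$ are integrable. Then every Ricci flow starting in a sufficiently small $C^\infty$ neighborhood of $g_{KE}$ is immortal. Up to rescaling and diffeomorphisms, it converges smoothly to the K\"ahler--Einstein metric of a small deformation of $N$.
\end{enumerate}
\end{theorem}

Statement (iii) combines three results. The metric $g_{KE}$ is a local maximum of the Yamabe functional \cite{DWW}. A negative Einstein metric with this property is dynamically stable, and nearby flows converge to nearby Einstein metrics \cite{Kro}. Finally, Einstein metrics near $g_{KE}$ are K\"ahler for nearby complex structures \cite{Koi}; see also \cite[Chapter 12]{Bes}.

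\subsection{Manifolds of general type}
Put $k=n+1$, and let $\Sigma$ be the smooth compact curve with affine equation $y^k=x^{2k}-1$. Let $\Z_k$ act by $y\mapsto e^{2\pi\sqrt{-1}/k}y$. The action is free away from the $2k$ points with $y=0$, at which $y$ is a local coordinate. Let $Q$ be the sum of these points. By the Riemann--Hurwitz formula, $\deg K_\Sigma=2k(k-2)$, so $K_\Sigma\equiv(k-2)Q$.

Let $\overline\Sigma$ be the conjugate curve. Using the diagonal action, define
\begin{equation*}
Y=(\Sigma^{n-1}\times\overline\Sigma)/\Z_k,\qquad Y'=\Sigma^n/\Z_k.
\end{equation*}
These are two complex structures on the same orbifold, and the product of the hyperbolic metrics gives a metric $g_0$ which is K\"ahler--Einstein for both. The singular set $S$ has $(2k)^n$ points. They are of type $\frac1k(1,\dots,1,-1)$ on $Y$, and of type $\frac1k(1,\dots,1)$ on $Y'$. Let $\pi:M\to Y'$ be the resolution of Section \ref{sec:glue}, which is a complex manifold.

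\begin{lemma}\label{lem:ample}
The divisor $K_M$ is ample, and
\begin{equation*}
K_Y^n=\frac{n!\,(2k(k-2))^n}k,\qquad K_M^n=K_Y^n-\frac{(2k)^n}k.
\end{equation*}
\end{lemma}
\begin{proof}
Let $\sigma:\widetilde M\to\Sigma^n$ be the blow-up of the fixed points, with total exceptional divisor $\widetilde D$. The quotient map $q:\widetilde M\to M$ has degree $k$, and is totally ramified along $\widetilde D$. Thus
\begin{equation*}
q^*K_M=\sigma^*K_{\Sigma^n}+(n-1)\widetilde D-(k-1)\widetilde D=\sigma^*K_{\Sigma^n}-\widetilde D,
\end{equation*}
which gives the two intersection numbers.

Let $Q_i$ be the pullback of $Q$ from the $i$th factor, and put $A=\sum_iQ_i$ and $B=\sigma^*A-\widetilde D$. The strict transforms $\widetilde Q_i=\sigma^*Q_i-\widetilde D$ have no common point. Given an irreducible curve, choose $i$ such that $\widetilde Q_i$ does not contain it. The formula $B=\widetilde Q_i+\sum_{j\ne i}\sigma^*Q_j$ then shows that $B$ has nonnegative degree on the curve. So $B$ is nef.

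The divisor $B+\lambda\sigma^*A$ is ample for large $\lambda$, and hence by convexity for all $\lambda>0$. Since $q^*K_M\equiv B+(k-3)\sigma^*A$ and $k\ge4$, we conclude that $K_M$ is ample.
\end{proof}

\begin{lemma}\label{lem:unobs}
All infinitesimal deformations of $M$ are integrable.
\end{lemma}
\begin{proof}
Let $p:E\to\PP^{n-1}$ be the projection. There is an exact sequence
\begin{equation*}
0\to p^*\mathcal O(-k)\to T_E\to p^*T_{\PP^{n-1}}\to0.
\end{equation*}
Since $n-1\ge2$, the groups $H^1(\PP^{n-1},\mathcal O((j-1)k))$ and $H^1(\PP^{n-1},T_{\PP^{n-1}}(jk))$ vanish for all $j\ge0$. Hence $H^1(E,T_E)=0$, and so $R^1\pi_*T_M=0$.

An invariant holomorphic vector field near a fixed point vanishes there, and therefore lifts to the blow-up. Thus $\pi_*T_M$ is the sheaf of invariant vector fields on $\Sigma^n$. The Leray spectral sequence, the K\"unneth formula and $H^0(\Sigma,T_\Sigma)=0$ now give
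\begin{equation*}
H^1(M,T_M)\cong H^1(\Sigma^n,T_{\Sigma^n})^{\Z_k}\cong\big(H^1(\Sigma,T_\Sigma)^{\Z_k}\big)^{\oplus n}.
\end{equation*}
The space $H^1(\Sigma,T_\Sigma)^{\Z_k}$ is tangent to the fixed locus of $\Z_k$ in Teichm\"uller space, which is smooth. Deforming each factor within this locus and repeating the construction gives a family of deformations of $M$ over a smooth base. Its Kodaira--Spencer map is the isomorphism above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Apply Proposition \ref{prop:reach} to $Y$. Since $Y$ is terminal and $K_Y$ is ample, the resulting manifold $X$ is of general type, with canonical model $Y$. Once the Song--Tian flow $g_{ST}$ has reached $Y$, it lifts to a smooth K\"ahler--Ricci flow on $\Sigma^{n-1}\times\overline\Sigma$. By Theorem \ref{thm:known}(i), it is immortal and $g_{ST}(T)/2T\to g_0$ smoothly as $T\to\infty$. This proves (i).

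The metric $g_0$ is also K\"ahler on $Y'$. By Theorem \ref{thm:glue}(iii), it is resolved by a K\"ahler--Ricci flow $g(t)$ on $M$. By Lemma \ref{lem:ample} and Theorem \ref{thm:known}(i), this flow is immortal and $g(t)/2t$ converges to the K\"ahler--Einstein metric of $M$. Lemma \ref{lem:unobs} allows us to apply Theorem \ref{thm:known}(iii). Choose $t_1\ge t_0$ such that $g(t_1)/2t_1$ lies in the interior of the neighborhood given there.

For large $T$, Theorem \ref{thm:glue}(ii) gives Ricci flows $g_T(t)$ on $M$ which resolve $g_{ST}(T)/2T$ and satisfy $g_T(t_0)\to g(t_0)$. By continuous dependence for smooth Ricci flows, they exist up to time $t_1$, and $g_T(t_1)\to g(t_1)$. So for large $T$ they are immortal, and converge to the K\"ahler--Einstein metric of a small deformation of $M$. Rescaling parabolically by $2T$ gives the required branch.

The number $K_M^n$ is unchanged under deformation, and the volume of the canonical bundle is a birational invariant of projective manifolds. The volume of $K_X$ is $K_Y^n$, so Lemma \ref{lem:ample} completes the proof.
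\end{proof}

\begin{remark}
By the uniqueness statement in \cite[Theorem A]{CHL1}, the flow $g(t)$ in this proof is the one constructed there from $Y'$. Since $Y$ and $Y'$ are isometric, a rule which excluded our branches by requiring orbifold points to persist would also exclude that K\"ahler--Ricci flow.
\end{remark}

\subsection{Kodaira dimension zero}
\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\Sigma=\C/\Z[\sqrt{-1}]$, with $\Z_4$ acting by multiplication by $\sqrt{-1}$, and put
\begin{equation*}
Y=(\Sigma\times\Sigma\times\overline\Sigma)/\Z_4.
\end{equation*}
This variety has $8$ singular points of type $\frac14(1,1,-1)$ and $28$ of type $\frac12(1,1,-1)$. It is terminal and $K_Y$ is torsion, so the resolution $X$ in Proposition \ref{prop:reach} has Kodaira dimension zero. By Theorem \ref{thm:known}(ii), applied on the covering torus, the Song--Tian flow $g_{ST}$ is immortal and converges smoothly to a flat orbifold metric $g_0$ on $Y$.

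Apply Theorem \ref{thm:glue} to $g_0$, with $S$ the set of points of order four. The resulting flow has $R\ge0$. For small $t$, the scalar curvature is positive somewhere, because $R_{g_E}>0$. By the strong maximum principle, $R_{g(t_0)}>0$ everywhere. By Theorem \ref{thm:glue}(ii), the same holds for the flows resolving $g_{ST}(T)$ when $T$ is large.
\end{proof}

\begin{remark}
The orbifold carrying this branch is a partial resolution of Ueno's threefold $\Sigma^3/\Z_4$, which is rational \cite{CT}.
\end{remark}

\end{document}
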